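\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}{Question}
\newtheorem*{claim}{Claim}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\U}{\mathcal{U}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\alg}{\mathrm{alg}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
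\DeclareMathOperator{\dv}{div}

\title[Forced polynomial differential equations]{Superposition and independence for forced polynomial differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equations $y^{(n)}+P(y,\dots,y^{(n-1)})=u$, where $P$ is an arbitrary polynomial and $u$ is differentially transcendental over its coefficients. In every order, we determine which of them are strongly minimal, which are internal to the constants, and which are Lie systems. The nonlinear internal equations are the Riccati hierarchy, a family attached to odd-dimensional quadrics, and a family of order five attached to $G_2$. For any other nonlinear equation that is not a composition, distinct solutions and their first $n-1$ derivatives are algebraically independent.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

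The solutions of an algebraic differential equation can be related in two extreme ways. All of them may be rational expressions in finitely many particular solutions, their derivatives, and constants. The equation then has a superposition rule, or, in model-theoretic terms, is \emph{internal to the constants}. At the other extreme, distinct solutions may satisfy no algebraic relation at all, which forces the equation to be \emph{strongly minimal}. Locating a given equation of high order between these extremes is usually difficult.

We do this for all forced equations in the polynomial class. Let $(k,\delta)$ be a differential field of characteristic zero, and write $y_i=\delta^i y$. A differential polynomial of order $n\geq1$ is in the \emph{polynomial class} if it has the form $f=cy_n+P(y_0,\dots,y_{n-1})$ with $c\in k^*$ and $P\in k[y_0,\dots,y_{n-1}]$. We consider
\begin{equation}\label{eq:main}
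f(y)=u,
\end{equation}
where $u$ is differentially transcendental over $k$, that is, an arbitrary function. As $u$ remains so over the differential closure of $k$, we assume that $k$ is differentially closed.

\begin{question}\label{q:min}
For which $f$ is equation \eqref{eq:main} strongly minimal, and what are then the relations between its solutions?
\end{question}

\begin{question}\label{q:sup}
For which $f$ does equation \eqref{eq:main} have a superposition rule?
\end{question}

Question \ref{q:min} was studied by DeVilbiss and Freitag \cite[Section 3]{DF}, for arbitrary differential polynomials, in their work on Poizat's problem about generic equations. They give a sufficient condition in terms of differential tangent spaces, and verify it for equations of large degree with independent differentially transcendental coefficients. Their first example is $y''+Q(y)=u$ with $Q$ generic of degree at least eight. Other proofs of strong minimality, such as \cite{NP}, \cite{Jaoui} and \cite{FJMN}, concern generic vector fields or particular families of low order.

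Question \ref{q:sup} belongs to the classification problem begun by Vessiot \cite{V93} and Lie \cite{LS}. Equations of order two were studied by Vessiot \cite{V95} and Wallenberg \cite{Wal}. A general theory in higher order is developed in \cite{CGL}, and the members of the Riccati hierarchy are shown to have superposition rules in \cite{GL} and \cite{GrL}. To our knowledge, no classification in arbitrary order was known for either question.

Both answers involve the same list. Write $y=\delta\tau/\tau$, so that each $\delta^j\tau/\tau$ is a differential polynomial in $y$, and consider the following three families.
\begin{enumerate}
\item[(R)] $L(\tau)/\tau$, where $L\in k[\delta]$ has order $n+1\geq2$.
\item[(Q)] $q_L(\tau)/\tau^2$, where $L\in k[\delta]$ is skew-adjoint of odd order $n+2\geq5$, and $q_L$ is the quadratic form in $\tau,\delta\tau,\dots$ such that $\delta(q_L(\tau))=\tau L(\tau)$.
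\item[(G)] $\Gamma(z_1,\dots,z_6)$, where $z_j=(e\delta)^j(\tau)/\tau$ for some $e\in k^*$, and
\begin{align*}
\Gamma={}&z_6-3z_1z_5-\tfrac53z_2z_4+\tfrac56z_3^2+6z_1^2z_4\\
&+\tfrac23z_1z_2z_3-\tfrac{16}9z_2^3-6z_1^3z_3+4z_1^2z_2^2 .
\end{align*}
\end{enumerate}
Family (R) is the Riccati hierarchy. In family (Q), the operator $\delta^5$ gives $y'''+3yy''+\frac72y'^2+4y^2y'+\frac12y^4$. Family (G) has order five.

We call $f$ \emph{standard} if $f=c\,h(y+b)+d$, with $h$ in one of these families, $c\in k^*$ and $b,d\in k$. We call $f$ \emph{exceptional} if $f(ay)$ is standard for some $a\in k^*$. It is \emph{linear} if it has degree one, and \emph{decomposable} if $f=h\circ g$ with $g$ and $h$ in the polynomial class.

\begin{mainthm}\label{thm:A}
Let $f$ be in the polynomial class, of order $n$. Assume that $f$ is not linear, exceptional or decomposable. Then \eqref{eq:main} is strongly minimal, and for any distinct solutions $a_1,\dots,a_m$, the elements $\delta^ia_j$ with $0\leq i<n$ and $1\leq j\leq m$ are algebraically independent over $k\langle u\rangle$.

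For $n\geq2$, equation \eqref{eq:main} is strongly minimal if and only if $f$ is neither decomposable nor exceptional.
\end{mainthm}

Nothing is assumed about the degree or the coefficients of $P$. The theorem applies, for instance, to $y''+Q(y)=u$ for every $Q$ of degree at least two, and to the forced van der Pol equation (Corollary \ref{cor:examples}).

\begin{mainthm}\label{thm:B}
Let $f$ be in the polynomial class, of order $n$. Then \eqref{eq:main} is almost internal to the constants if and only if $f$ is linear or exceptional, and it is then internal. In the exceptional case, its binding group over $k\langle u\rangle^{\alg}$ is $\mathrm{PGL}_{n+1}$ or $\mathrm{PSp}_{n+1}$ acting on $\PP^n$, or $\mathrm{SO}_{n+2}$ acting on a quadric of odd dimension $n$, or $G_2$ acting on one of its two flag varieties of dimension five.
\end{mainthm}

Lie and Vessiot also allowed transcendental superposition rules. By Lie's theorem, these exist when the vector fields of the system generate a finite-dimensional Lie algebra. We say in that case that $f$ is \emph{of Lie type} (Definition \ref{def:lie}).

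\begin{mainthm}\label{thm:C}
A polynomial $f$ in the polynomial class is of Lie type if and only if it is linear, exceptional, or of the form $h(\delta(ay))$ with $h$ standard and $a\in k^*$.
\end{mainthm}

We do not treat differentially algebraic forcing terms, nor equations outside the polynomial class.

The proofs translate the problem into algebraic group theory. For an indecomposable nonlinear internal equation, the binding group compactifies the space of initial conditions into a flag variety $X$. We show that $y$ is the logarithmic derivative of an equation of the boundary. Rescaling the independent variable then deforms $X$ into a variety of polynomials with a torus action, whose fixed points are roots of an indicial equation. Thus $X$ has Euler characteristic at most $\dim X+1$, which leaves three kinds of varieties. The rescaling is Painlev\'e's $\alpha$-method, and the limit carries an action of the kind studied by Akyildiz and Carrell \cite{AC}.

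Section \ref{sec:prel} describes the intermediate differential fields of \eqref{eq:main} and gives a criterion for linearity. Section \ref{sec:int} classifies the indecomposable internal equations. Section \ref{sec:comp} treats compositions and proves Theorems \ref{thm:B} and \ref{thm:C}. There we split an exact sequence of Lie algebras, turn the splitting into an identity between functions, and examine its poles. This is an infinitesimal form of a technique used for logarithmic-differential pullbacks by Jin and Moosa \cite{JinM} and by Eagles and Jimenez \cite{EJ}. Section \ref{sec:min} proves Theorem \ref{thm:A}.

\section{Preliminaries}\label{sec:prel}

\subsection{Forced equations as $D$-varieties}

We work in a saturated model $\U$ of $\mathrm{DCF}_0$, with constants $\C$, in which $k$ is small. We refer to \cite{Pillay} for geometric stability theory. Put $K=k\langle u\rangle$. Affine changes of $y$ and $u$ over $k$ affect none of the properties under study, so we take $f=y_n+P$.

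A \emph{$D$-variety} is a variety whose structure sheaf has a derivation extending $\delta$. We use the following standard facts (see \cite{Buium}). A \emph{$D$-subvariety} is a closed subvariety whose ideal is stable under the derivation. The solutions in $\U$ of the associated differential equation are Zariski dense in every $D$-subvariety. Closures of images of $D$-subvarieties under $D$-morphisms are $D$-subvarieties, as are the loci where a coherent module with a compatible derivation jumps in rank. A finite-dimensional differential module over $\U$ has a basis of horizontal vectors.

Write $\partial_i=\partial/\partial y_i$ and $\pi=\partial_{n-1}P$. Letting $\delta$ act on coefficients, define derivations of $\U[y_0,\dots,y_{n-1}]$ by
\[
A=\delta+\sum_{i<n-1}y_{i+1}\partial_i-P\partial_{n-1},\qquad B=\partial_{n-1},\qquad D=A+uB .
\]
Then $(\Aff^n,D)$ is the $D$-variety of \eqref{eq:main}. We denote by $Y$ the set of solutions of \eqref{eq:main}, and identify $a\in Y$ with $(a,\dots,\delta^{n-1}a)\in\Aff^n$. The next observation is a form of \cite[Proposition 3.1]{DF}.

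\begin{lemma}\label{lem:generic}
Every point of $Y$ is generic in $\Aff^n$ over $K$. Hence $Y$ is the set of realizations of a stationary type $p$ over $K$, and $\Aff^n$ has no proper nonempty $D$-subvariety defined over $K^{\alg}$.
\end{lemma}

\begin{proof}
If $a\in Y$, then $u\in k\langle a\rangle$, so $a$ is differentially transcendental over $k$. Now $k\{y\}$ is the polynomial ring in $y_0,\dots,y_{n-1}$ over $k\{f\}$.
\end{proof}

We may therefore identify $K\langle a\rangle$ with $k\langle y\rangle$, and $u$ with $f$.

\begin{definition}\label{def:lie}
Let $\fg(f)$ be the smallest $k$-Lie algebra of polynomial vector fields that contains $B$ and is stable under $\ad A$. We say that $f$ is \emph{of Lie type} if $\fg(f)$ is finite-dimensional.
\end{definition}

If $P$ has constant coefficients, this says that the vector fields $A+uB$, for constant $u$, generate a finite-dimensional Lie algebra, which is Lie's condition. The algebra $\fg(f)$ is generated by $B_0=B$ and the $B_{j+1}=[B_j,A]$. Such chains of brackets are familiar in control theory, and appear in Igonin's study of Miura transformations \cite{Igonin}. From $B_{j+1}y_i=B_j(Ay_i)-A(B_jy_i)$ we get, by induction on $j$ and for $i<n$,
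\begin{equation}\label{eq:triangle}
B_jy_i=\begin{cases}0&\text{if } i+j<n-1,\\ 1&\text{if } i+j=n-1,\\ -\pi&\text{if } i+j=n.\end{cases}
\end{equation}
In particular $B_0,\dots,B_{n-1}$ is a basis of the module of polynomial vector fields.

\begin{lemma}\label{lem:descent}
A finite-dimensional $K$-space of polynomial vector fields which is stable under $\ad D$ is defined over $k$, and is stable under $\ad A$ and $\ad B$.
\end{lemma}

\begin{proof}
Take its reduced echelon basis $(\xi_i)$ with respect to the monomial vector fields. Suppose that the coefficients involve some $u_j=\delta^ju$, with $j\geq0$ maximal. Then $[D,\xi_i]-u_{j+1}\,\partial\xi_i/\partial u_j$ is defined over $k(u_0,\dots,u_j)$. As $\partial\xi_i/\partial u_j$ vanishes in the pivot positions, the coordinates of $[D,\xi_i]$ in our basis lie in that field. So $\partial\xi_i/\partial u_j=0$ for all $i$, a contradiction. The $\xi_i$ are thus defined over $k$, and we conclude by separating the powers of $u$ in $[A,\xi_i]+u[B,\xi_i]$.
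\end{proof}

\subsection{Intermediate differential fields}

\begin{fact}[Differential L\"uroth theorem, {\cite[Chapter II]{Ritt}}, \cite{Kolchin}]
Every differential field between $k$ and $k\langle y\rangle$ is of the form $k\langle g\rangle$.
\end{fact}

\begin{lemma}\label{lem:luroth}
If there is a differential field $E$ with $K\subsetneq E\subsetneq k\langle y\rangle$, then $E=k\langle g\rangle$ and $f=h\circ g$, with $g$ and $h$ in the polynomial class.
\end{lemma}

\begin{proof}
Write $E=k\langle g\rangle$ and $f=h\circ g$, with $g\in k\langle y\rangle$ of order $r$ and $h\in k\langle w\rangle$ of order $m$. Orders add under composition, so $n=m+r$. With $S=\partial h/\partial w_m$, the chain rule gives $(S\circ g)\,\partial_rg=1$. Hence $S\circ g$ has order at most $r$, and $S\in k(w_0)$.

Viewed as a rational function of $y_r$, the map $g$ pulls $S\,dw_0$ back to $dy_r$. So $S\,dw_0$ has no zero and only one pole on $\PP^1$. After a M\"obius transformation of $g$ over $k$ we have $S=1$. Thus $g=y_r+P_g$ and $h=w_m+P_h$, with $P_g$ and $P_h$ rational of lower order. Both inclusions being strict, $r,m\geq1$. The ring $k(y_0,\dots,y_{r-1})[y_r,\dots,y_n]$ is the polynomial ring in $g,\dots,\delta^mg$ over $k(y_0,\dots,y_{r-1})$, and it contains $f$. So $P_h$ is a polynomial.

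Let $\mathcal T$ be the module of polynomial vector fields over $K$ that kill $E$. It has generic rank $r$ and is stable under $\ad D$. By Lemma \ref{lem:generic}, its values span a space of dimension $r$ at every point of $\Aff^n$. Suppose that the denominator of $P_g$ has an irreducible factor $\Delta$, of order $s<r$. Each $\xi\in\mathcal T$ kills $g$, so $\xi\Delta\in(\Delta)$. Using $\xi D=D\xi-[D,\xi]$, we see by induction that $\mathcal T$ preserves the ideal $(\Delta,D\Delta,\dots,D^m\Delta)$. Where $\partial_s\Delta\neq0$, this ideal defines a nonempty smooth variety of dimension $n-m-1=r-1$. It cannot be tangent to $\mathcal T$, so $P_g$ is a polynomial.
\end{proof}

Passing to the algebraic closure creates no new intermediate fields:

\begin{lemma}\label{lem:exchange}
Let $f$ be indecomposable and $a\in Y$. If $b\in K\langle a\rangle^{\alg}\setminus K^{\alg}$, then $a\in K\langle b\rangle^{\alg}$.
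\end{lemma}

\begin{proof}
Put $M=k\langle y\rangle^{\alg}$ and $E=K\langle b\rangle^{\alg}$. The space $\Omega_{M/K}$ has basis $dy_0,\dots,dy_{n-1}$, and $D$ acts on it by $D\,dy_i=dy_{i+1}$ for $i<n-1$ and $D\,dy_{n-1}=-dP$. The subspace $M\,dE$ is stable. So the tuple $\bar r$ of coefficients of its reduced echelon basis satisfies $\delta\bar r\in k[y_0,\dots,y_{n-1},\bar r]$. If $\bar r$ depended on some $y_j$ with $j\geq n$ maximal, then $\delta\bar r$ would depend on $y_{j+1}$. Hence $\bar r$ is algebraic over $k(y_0,\dots,y_{n-1})$.

Let $\Sigma$ be the locus of $(y_0,\dots,y_{n-1},M\,dE)$ over $K^{\alg}$, in the product of $\Aff^n$ and a Grassmannian. It is an irreducible $D$-variety, projective and generically finite over $\Aff^n$. The support of $\Omega_{\Sigma/\Aff^n}$ maps onto a proper $D$-subvariety, so it is empty by Lemma \ref{lem:generic}. Thus $\Sigma\to\Aff^n$ is finite and unramified, hence \'etale, hence an isomorphism. So $\bar r$ lies in $K^{\alg}(y_0,\dots,y_{n-1})$. As $k$ is algebraically closed, it lies in $k(y_0,\dots,y_{n-1})$.

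It follows that $E=\{x\in M:dx\in M\,dE\}$ is stable under $\mathrm{Gal}(M/k\langle y\rangle)$. The minimal polynomial of $b$ over $k\langle y\rangle$ therefore has coefficients in $E$, and they are not all in $K$. By Lemma \ref{lem:luroth}, $E\cap k\langle y\rangle=k\langle y\rangle$.
\end{proof}

\subsection{A criterion for linearity}

The following rests on the finiteness of the Wronski map, as in \cite{EH}.

\begin{lemma}\label{lem:wronski}
Let $F$ be a differential field, let $R\in F[y_0,\dots,y_{n-1}]$, and let $D$ be the derivation of this ring defined by the equation $y_n+R=0$. If the $D^jy_0$ span a finite-dimensional $F$-space, then $\deg R\leq1$.
\end{lemma}

\begin{proof}
We may assume that $F$ is differentially closed, with constants $C$. Then $y_0=\sum v_ix_i$, where the $x_i$ are polynomials killed by $D$ and the $v_i\in F$ are linearly independent over $C$. Since $y_j=\sum\delta^j(v_i)x_i$, and constants are linearly disjoint from $F$ over $C$, we have $F[y_0,\dots,y_{n-1}]=F\otimes_CC[\bar x]$. So $X=\operatorname{Spec}C[\bar x]$ is a closed subvariety of $V=\bigoplus Cv_i$ with $X_F=\Aff^n$. In particular $X$ has a nowhere vanishing $n$-form $\omega_0$ over $C$, and $dy_0\wedge\dots\wedge dy_{n-1}=e\omega_0$ with $e\in F^*$.

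Thus, for all $x\in X(C)$, the Wronskian of a basis of $T_xX\subset V$ lies in $eC^*$. The Wronskian is a $C$-linear map on $\bigwedge^nV$ which kills no nonzero decomposable vector. It therefore defines a finite morphism from the Grassmannian to a projective space. So $T_xX$ does not depend on $x$, and $X$ is an affine subspace of $V$. The functions $D^jy_0$ are affine on $X$, and the first $n$ of them are coordinates. Hence $R=-D^ny_0$ is affine in $y_0,\dots,y_{n-1}$.
\end{proof}

\section{Internal equations}\label{sec:int}

Unless stated otherwise, $y_i$ has \emph{weight} $i+1$ and $\partial_i$ has weight $-i-1$. We put $z_j=(\delta+y)^j(1)$, so that $z_j=\delta^j\tau/\tau$ when $y=\delta\tau/\tau$. It has weight $j$, and $z_1,\dots,z_n$ are coordinates on $\Aff^n$.

\subsection{The exceptional families}\label{sub:model}

\begin{proposition}\label{prop:exc}
If $f$ is exceptional, then $p$ is $\C$-internal.
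\end{proposition}

\begin{proof}
In families (R) and (Q), each solution is $\delta\tau/\tau$ for a solution $\tau$ of the linear equation $L\tau=u\tau$, respectively $L\tau=2u\,\delta\tau+\delta(u)\tau$.

For family (G), we may replace $\delta$ by $e\delta$ and $y$ by $ey$, and so assume $e=1$. Let $\fs$ be the Lie algebra of type $G_2$, with simple roots $\alpha$ (short) and $\beta$, and highest root $\theta=3\alpha+2\beta$. Let $X$ be its adjoint variety, the closed orbit in $\PP(\fs)$, and identify $H^0(X,\mathcal O(1))$ with $\fs$. Let $\tau$ be the section given by a highest root vector. Let $N$ and $N^+$ belong to a principal $\mathfrak{sl}_2$-triple, with $N$ lowering heights by one, and let $B\in\fs$ be a highest root vector. The cell $\{\tau\neq0\}$ has coordinates $x_0,\dots,x_4$ of weights $1,\dots,5$ for the principal grading. The fields $N,N^+,B$ have weights $1,-1,-5$. Put $y=N\tau/\tau$ and $y_j=N^jy$, so that $z_j=N^j\tau/\tau$.

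The vector $N^5\tau$ is a nonzero element of the Cartan subalgebra, orthogonal to the grading element. As $\theta$ is not regular, it does not vanish on $N^5\tau$. So $By_4=Bz_5$ is a nonzero constant, which we scale to $1$. As in \eqref{eq:triangle}, the field $(\ad N)^{4-j}B$ sends $y_j$ to $\pm1$, while it kills $x_0,\dots,x_{j-1}$ by weight. Hence $y_0,\dots,y_4$ are coordinates on the cell, and $B=\partial_4$. So $\delta+N+uB$ is the derivation of an equation $f_0(y)=u$, with $f_0$ homogeneous of weight six. This equation is internal, as it comes from a linear system on $\fs$. It remains to see that $f_0=\Gamma$.

We have $N^+z_j=j(11-j)z_{j-1}$. As $f_0=0$ is the relation expressing $z_6$ through $z_1,\dots,z_5$ on the cell, $f_0$ is killed by $\sum j(11-j)z_{j-1}\,\partial/\partial z_j$. An element of the kernel of this derivation is determined by its restriction to $z_1=0$. So in weight six the kernel has dimension four, with basis $I_6,J,I_2I_4,I_2^3$, where
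\begin{gather*}
I_2=z_2-\tfrac9{10}z_1^2,\qquad I_4=z_4-\tfrac{14}5z_1z_3+\tfrac{28}{15}z_2^2,\\
I_6=z_6-3z_1z_5+5z_2z_4-\tfrac{35}{12}z_3^2,\\
J=10z_2z_4-\tfrac{35}4z_3^2-9z_1^2z_4+14z_1z_2z_3-\tfrac{56}9z_2^3 .
\end{gather*}
Write $f_0=I_6+\kappa_1J+\kappa_2I_2I_4+\kappa_3I_2^3$.

For $x\neq0$ in the cone over $X$, consider the polynomial $\tau_x(t)=\langle e^{tN}\tau,x\rangle$. The regular nilpotent $N$ has a unique zero on $X$, the origin of the cell. By Borel's fixed point theorem, the translates of the cell by $e^{tN}$ cover $X$. So $x\mapsto\tau_x$ is an immersion, and $f_0(\tau_x'/\tau_x)=0$. Take $x$ in the root space of $-3\alpha-\beta$, so that $\tau_x$ is a multiple of $t$. This gives $\kappa_3=0$. The tangent space to the cone at $x$ is spanned by a coroot and the root spaces of $-\theta$, $-3\alpha-\beta$, $-2\alpha-\beta$, $-\alpha$ and $\beta$. So $t^j$ solves the linearized equation at $\tau=t$ for $j=0,1,2,4,5,6$. The indicial polynomial of that equation is
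\[
j(j-1)(j-2)\bigl[(j-3)(j-4)(j-5)-3(j-3)(j-4)+\lambda(j-3)+\mu\bigr],
\]
with $\lambda=-9\kappa_1-\frac9{10}\kappa_2$ and $\mu=\frac{63}{25}\kappa_2$. Thus $\lambda=6$ and $\mu=-6$. This gives $\kappa_1=-\frac37$ and $\kappa_2=-\frac{50}{21}$, and expanding yields $\Gamma$.
\end{proof}

\subsection{Binding groups and poles}

A variety $X$ over $\C$ gives a $D$-variety $X_\U$, on which the derivation acts through the scalars.

\begin{proposition}\label{prop:open}
Suppose that $p$ is $\C$-internal. Its binding group action over $K^{\alg}$ is that of a connected linear algebraic group $G$ on a homogeneous space $X$ over $\C$, and:
\begin{enumerate}
\item $\Aff^n$ embeds as an open subset of $X_\U$, compatibly with the derivations, and its complement $Z$ contains no nonempty $D$-subvariety;
\item $\fg(f)$ normalizes $\fa=\U\otimes\Lie G$, and $\fa$ is defined over $k$ and stable under $\ad A$;
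\item $f$ is of Lie type.
\end{enumerate}
\end{proposition}

\begin{proof}
The field $k\langle y\rangle^{\alg}$ has the same constants as $k$, so the binding group is transitive on $Y$. It is connected \cite[Corollary 2.5]{JM}. Its action is definably isomorphic to a faithful algebraic action of $G(\C)$ on $X(\C)$. The bijection $Y\to X(\C)$ is generically given by a birational $D$-map $\varphi\colon\Aff^n\dashrightarrow X_\U$. If $\sigma\in\Aut(\U/K^{\alg}\C)$ induces $\gamma\in G(\C)$, then
\begin{equation}\label{eq:twist}
\varphi^\sigma=\gamma^{-1}\circ\varphi .
\end{equation}
So the open set where $\varphi$ is regular and \'etale is invariant under these automorphisms. It meets $Y$, hence contains $Y$.

Its complement is a $D$-subvariety. Indeed, embed $X$ in a projective space over $\C$, and write $\varphi=(F_0:\dots:F_l)$ with coprime polynomials. Then $DF_i=cF_i$ for a polynomial $c$. So the base locus is $D$-invariant, as are the preimage of the boundary of $X$ and the ramification locus. Having no point in $Y$, the complement is empty. Thus $\varphi$ is an open immersion. By \eqref{eq:twist} its image contains $X(\C)$, which proves (1). Since $X$ is rational and the stabilizers of a faithful action are linear, Chevalley's theorem shows that $G$ is linear.

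The space $\fa$ is stable under $\ad D$. It is determined by the binding group, which is normalized by $\Aut(\U/K)$, so it is defined over $K$. By Lemma \ref{lem:descent} it is defined over $k$ and stable under $\ad A$ and $\ad B$. Its normalizer thus contains $B$ and is stable under $\ad A$, which proves (2). As $\fa$ is transitive, a vector field that centralizes it is determined by its value at one point. So the normalizer is finite-dimensional, which proves (3).
\end{proof}

\begin{proposition}\label{prop:lieint}
If $f$ is indecomposable and of Lie type, then $p$ is $\C$-internal.
\end{proposition}

\begin{proof}
For $a\in Y$, let $\rho(a)\subset\U\otimes\fg(f)$ be the subalgebra of fields vanishing at $a$. It is stable under $\ad D$, so in a horizontal basis it is a constant point of a Grassmannian. Its type over $K$ is thus $\C$-internal. By Lemma \ref{lem:luroth}, either $K\langle\rho(a)\rangle=K\langle a\rangle$ and we are done, or $\rho(a)$ is defined over $K$.

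In the second case $\rho(a)=0$ by Lemma \ref{lem:generic}, so $\fg(f)$ is spanned by $B_0,\dots,B_{n-1}$. Then $\xi y_0\in k$ for all $\xi\in\fg(f)$. From $\xi A=[\xi,A]+A\xi$ we get $\xi(A^iy_0)\in k$ for all $i$. So the $B_j$ have coefficients in $k$ and $B_jP\in k$. Hence $f$ is linear, and $p$ is internal.
\end{proof}

Let $s$ be a local equation of a prime divisor of $X_\U$ which is not a $D$-subvariety. Then $Ds$ is a unit at the generic point of the divisor. If a rational function $F$ has order $\mu$ along it, then
\begin{equation}\label{eq:pole}
DF/F-\mu\,Ds/s\quad\text{is regular along the divisor.}
\end{equation}
In particular $DF$ has order $\mu-1$ if $\mu\neq0$, and \emph{$DF$ never has a simple pole}.

\begin{proposition}\label{prop:tau}
Suppose that $f$ is indecomposable and nonlinear, and that $p$ is $\C$-internal. Then $G$ is simple, $X$ is its quotient by a maximal parabolic subgroup, and $\U\otimes\fg(f)=\fa$. After multiplying $y$ by an element of $k^*$, we have $y=\delta\tau/\tau$ for a section $\tau\in\U\otimes H^0(X,\mathcal O(1))$ whose divisor is the prime divisor $Z$.
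\end{proposition}

\begin{proof}
If $Z$ were empty, $y$ would lie in $\U\otimes\mathcal O(X)$, and Lemma \ref{lem:wronski} would make $f$ linear. So $Z$, the complement of an affine open set, is a nonzero divisor. Its components freely generate $\Pic X_\U$, because $\Aff^n$ has no nonconstant unit and has trivial Picard group.

Write $X=G/H$. As $X$ is simply connected, $H$ is connected. Suppose that $H$ lies in no proper parabolic subgroup. By the Borel--Tits theorem its image in $G/R_u(G)$ is reductive. The connected centre of that image is central, since the centralizer of a noncentral torus is a proper Levi subgroup. So every character of $H$ has a power that extends to $G$. The exact sequence $X^*(G)\to X^*(H)\to\Pic X\to\Pic G$ then makes $\Pic X$ finite, a contradiction.

So $H$ lies in a maximal parabolic subgroup $\Pi$. If $H\neq\Pi$, the map $X\to G/\Pi$ gives an equivalence relation on $Y$ with infinitely many classes, all infinite. It is invariant under the binding group, hence definable over $K^{\alg}$ and a tuple of constants. The tuples of constants for which the same formula defines such a relation form a $K^{\alg}$-definable set, which has a point in $K^{\alg}$. A code for a class of the resulting relation contradicts Lemma \ref{lem:exchange}. Hence $H=\Pi$, and $G$ is simple since it acts faithfully.

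The derivations of $\fa$ are inner. Its centralizer is zero, as parabolic subalgebras are self-normalizing. So $\fg(f)\subset\fa$. The space $\U\otimes\fg(f)$ is spanned by its horizontal elements, and by \eqref{eq:twist} these form an ideal of $\Lie G$. Thus $\U\otimes\fg(f)=\fa$.

As $\Pic X=\mathbb Z$, the divisor $Z$ is prime and is cut out by a section $\tau$ of the ample generator $\mathcal O(1)$. The polynomial $w=\delta\tau/\tau$ has a simple pole along $Z$. The form $\omega=dy_0\wedge\dots\wedge dy_{n-1}$ has divisor $-\iota Z$, where $\iota>0$ is the index of $X$. Its Lie derivative along $D$ is $-\pi\omega$. Therefore
\begin{equation}\label{eq:div}
\pi-\iota w\in\U .
\end{equation}

\begin{claim}
$B_jw\in\U$ for all $j\leq n-1$.
\end{claim}

Indeed, $y$ has a pole of some order $m\geq1$ along $Z$. By \eqref{eq:triangle}, the function $B_j(Dy/y)$ equals $0$, or $1/y$, or $-\pi/y-Dy/y^2$. Each of these is regular along $Z$, since $\pi$ has a simple pole and $Dy$ has a pole of order $m+1\leq2m$. By \eqref{eq:pole}, $Dy/y+mw$ is regular along $Z$, and $B_j$ is a regular vector field on $X_\U$. So $B_jw$ is regular on the projective variety $X_\U$, which proves the claim.

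Let $s$ be the order of $w$. By \eqref{eq:triangle} and the claim, $\partial_sw=B_{n-1-s}w$ is some $c\in\U^*$. If $s\geq1$, then also
\[
B_{n-s}w=\partial_{s-1}w-c\pi\in\U .
\]
This is impossible, as $\partial_{s-1}w$ does not involve $y_s$ while $\pi$ does by \eqref{eq:div}. So $w=cy+c'$, and $c\in k^*$ by \eqref{eq:div}. We remove $c'$ by multiplying $\tau$ by a suitable element of $\U^*$.
\end{proof}

\subsection{Degeneration}\label{sub:deg}

Until the end of the section, we keep the assumptions of Proposition \ref{prop:tau}, with $y=\delta\tau/\tau$ and $f=y_n+P$. On $\Aff^n$, the functions $z_j=(D+y)^j(1)=\delta^j\tau/\tau$ span a $\U$-space of some finite dimension $d\geq n+1$. We write
\begin{equation}\label{eq:rel}
z_d=\sum_{j<d}a_jz_j,\qquad a_j\in\U .
\end{equation}

\begin{lemma}\label{lem:weight}
Every monomial of $f$ has weight at most $n+1$.
\end{lemma}

\begin{proof}
Let $\nu$ be the minimum of $(n-i_1-\dots-i_l)/(l-1)$ over the monomials $y_{i_1}\cdots y_{i_l}$ of $P$ with $l\geq2$. We must show that $\nu\geq1$. Note that $\nu>-n$. In this proof only, give $y_i$ the weight $\nu+i$. Then $D$ raises weights by at most one, and its part of weight one is the $\U$-linear derivation
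\[
D_0=\sum_{i<n-1}y_{i+1}\partial_i-P_0\partial_{n-1},
\]
where $P_0$ is the sum of the terms that achieve the minimum.

Suppose that $\nu<1$. For $j\geq1$, the polynomial $z_j$ then has weight at most $\nu+j-1$, and its part of that weight is $D_0^{j-1}y$. As $\nu+d-1>0$, relation \eqref{eq:rel} gives $D_0^{d-1}y=0$. Apply Lemma \ref{lem:wronski} to the field $\U$ with the zero derivation. We get $\deg P_0\leq1$, a contradiction.
\end{proof}

Let $f_0$ be the part of $f$ of weight $n+1$. For a polynomial $F$ of weight at most $j$, put $F^{[j]}=\varepsilon^jF(y_0/\varepsilon,\dots,y_{n-1}/\varepsilon^n)$, a polynomial in $\varepsilon$. Let $\X\subset\PP^{d-1}\times\Aff^1$ be the closure of the image of
\[
\Aff^n\times\Aff^1\to\PP^{d-1}\times\Aff^1,\qquad(\bar y,\varepsilon)\mapsto\bigl((z_0^{[0]}:\dots:z_{d-1}^{[d-1]}),\varepsilon\bigr).
\]
It is projective and flat over $\Aff^1$, and its fibres over $\varepsilon\neq0$ are all isomorphic. In homogeneous coordinates $\tau_j$, its open subset $\tau_0\neq0$ is $\Aff^n\times\Aff^1$. Its ideal is stable under the derivation which kills $\varepsilon$, is $\varepsilon\delta$ on $\U$, sends $\tau_j$ to $\tau_{j+1}$ for $j<d-1$, and sends $\tau_{d-1}$ to $\sum\varepsilon^{d-j}a_j\tau_j$.

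\begin{proposition}\label{prop:euler}
The family $\X\to\Aff^1$ is smooth with irreducible fibres, and $\X_1=X_\U$. The action of $G$ on $X$ is one of those listed in Theorem \ref{thm:B}. The coefficient of $y^{n+1}$ in $f$ is nonzero.
\end{proposition}

\begin{proof}
View a point of $\PP^{d-1}$ as a polynomial $\tau(t)=\sum\tau_jt^j/j!$, up to a scalar. At $\varepsilon=0$, the derivation above generates the translations in $t$. So the scheme $\X_0$ is invariant under translations. Its open subset $\tau(0)\neq0$ is $\Aff^n$. The translates of this subset cover $\X_0$, and they all contain the point $\tau=1$. Hence $\X_0$ is smooth and irreducible, and the family is smooth.

The common zeros of the sections $\delta^j\tau$ form a $D$-subvariety of $Z$, so there are none. These sections define a finite birational morphism $X_\U\to\X_1$. It is an isomorphism because $\X_1$ is smooth.

Thus $X$ and $\X_0$ have the same Euler characteristic $\chi$. The scalings of $t$ act on $\X_0$, and $\chi$ is the number of their fixed points, which are monomials $t^m$. Every point of $\X_0$ satisfies $f_0(\tau'/\tau)=0$, with derivatives taken in $t$. Write $f_0(m/t)=I(m)t^{-n-1}$. The polynomial $I$ has degree at most $n+1$, and its linear term is $(-1)^nn!\,m$. So $\chi\leq\deg I\leq n+1$.

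On the other hand, $X$ has no odd cohomology and has nonzero cohomology in each even degree up to $2n$. So its Poincar\'e polynomial is $1+q+\dots+q^n$, and $\deg I=n+1$. The latter proves the last assertion.

The Poincar\'e polynomial of $G/\Pi$ is $\prod(1-q^{\operatorname{ht}\gamma+1})/(1-q^{\operatorname{ht}\gamma})$, over the roots $\gamma$ of the unipotent radical of $\Pi$. It vanishes at a primitive $(n+1)$-th root of unity, so some root has height at least $n$. Compare the greatest height of a root with the least dimension of a flag variety:
\[
\begin{array}{c|ccccccccc}
&A_r&B_r&C_r&D_r&E_6&E_7&E_8&F_4&G_2\\ \hline
\text{height}&r&2r-1&2r-1&2r-3&11&17&29&11&5\\
\text{dimension}&r&2r-1&2r-1&2r-2&16&27&57&15&5
\end{array}
\]
Here $r\geq4$ in type $D$. So $G$ has type $A$, $B$, $C$ or $G_2$, and $X$ has the least possible dimension. These are the actions of Theorem \ref{thm:B}.
\end{proof}

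\subsection{Normal forms}

\begin{theorem}\label{thm:indec}
If $f$ is indecomposable and nonlinear, and $p$ is $\C$-internal, then $f$ is exceptional. It is standard when $y$ is normalized as in Proposition \ref{prop:tau}.
\end{theorem}

\begin{proof}
In $k\{y\}$, write $f=z_{n+1}+\Phi(z_1,\dots,z_n)$. On $\Aff^n$ we then have $z_{n+1}=u-\Phi$.

\emph{Suppose that $X=\PP^n$.} Then $d=n+1$, so $\deg\Phi\leq1$ by \eqref{eq:rel}, and $f$ is in family (R).

\emph{Suppose that $X$ is a quadric of odd dimension $n\geq3$.} Then $d=n+2$, and $z_{n+1}+\Phi=u$ is the affine equation of the quadric $\X_1$. So $\deg\Phi=2$, and $q=\tau^2f$ is a quadratic form in the $\delta^j\tau$, not divisible by $\tau$. The ideal generated by $q-u\tau^2$ is stable under the derivation of $\X_1$. As $\delta^{n+2}\tau$ occurs in $\delta q$ only through $\tau\,\delta^{n+2}\tau$, we get $\delta q\equiv cq$ modulo $\tau$ for some scalar $c$, necessarily in $k$. Choose $e\in k^*$ with $\delta e=-ce$. Then $\delta(eq)=\tau L(\tau)$ for some $L\in k[\delta]$ of order $n+2$. The variational derivative of the left side vanishes, so $L+L^*=0$. Thus $ef$ is in family (Q).

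\emph{Suppose that $X$ is the adjoint variety of $G_2$.} Filter $\fa$ by weight. If $\xi\in\fa$ has weight at most $j$, rescale it as we rescaled polynomials. This gives a vertical vector field on $\X$, regular outside $\X_0$ and on $\Aff^5\times\Aff^1$, hence everywhere. So $\operatorname{gr}\fa$ consists of vector fields on $\X_0$. By \eqref{eq:triangle}, the leading parts of $B_0,\dots,B_4$ span the tangent spaces of $\Aff^5$. Using translations, we see that $\X_0$ is homogeneous. It is therefore a flag variety with the same Betti numbers and the same anticanonical degree as $X$. The first condition leaves $\PP^5$, the quadric and $X$, whose anticanonical degrees $6^5$, $2\cdot5^5$ and $18\cdot3^5$ are distinct. Hence $\X_0\cong X_\U$, and $\operatorname{gr}\fa$ is its whole algebra of vector fields.

This algebra contains the Euler field $E=\sum(i+1)y_i\partial_i$ and the generator $N$ of the translations, which is the leading part of $A$. The tangent weights of $E$ at the origin are $1,\dots,5$. They are the values of $E$ on the roots $\beta,\beta+\alpha,\beta+2\alpha,\beta+3\alpha,2\beta+3\alpha$, so $E$ defines a principal grading. The field $N$ has weight one and $(\ad N)^4B\neq0$, so $N$ is a principal nilpotent. Thus $(\X_0,E,N)$ is isomorphic to the model of Subsection \ref{sub:model}. In both, $y=-\frac13\dv N$. Hence $f_0=\Gamma$ and $\operatorname{gr}\fa=\U\otimes\fs$.

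Lift $E$ to an element of $\fa$ defined over $k$. The lift acts diagonalizably on $k[y_0,\dots,y_4]$ and on $\fa$. Let $x_i$ be its eigenvector with leading part $y_i$. In the coordinates $x_i$ we have $\fa=\U\otimes\fs$ and $B=\partial/\partial x_4$, and $x_0-y\in k$. As $A$ normalizes $\fa$, it takes the form $\delta+N+\eta$, with $\eta\in k\otimes\fs$ of weight at most zero. By the Drinfeld--Sokolov normal form \cite{DS}, a change of coordinates in $\exp(k\otimes\fs_{<0})$ brings it to
\[
A=\delta+N+aN^++vB,\qquad a,v\in k .
\]
Such a change fixes $B$ and translates $x_0$ by an element of $k$.

Finally, multiply by $e\in k^*$, replace $x_i$ by $e^{i+1}x_i$, and remove the resulting multiple of $E$ using $\exp(kN^+)$. A computation in $\mathfrak{sl}_2$ gives
\[
eD=e\delta+N+\bigl(e^2a+c(2e\,\delta^2e-(\delta e)^2)\bigr)N^++e^6(u+v)B,
\]
for a nonzero rational number $c$. As $k$ is differentially closed, we can choose $e$ so that the coefficient of $N^+$ vanishes. The new first coordinate is $e(y+b)$ for some $b\in k$. So $e^6(f+v)=h(y+b)$ with $h$ in family (G).
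\end{proof}

\section{Compositions and splitting}\label{sec:comp}

Let $f=h\circ g$, with $h$ and $g$ of orders $m$ and $r$, which we may take with leading coefficients $1$. Put $w=g(y)$. In the coordinates $w_0,\dots,w_{m-1},y_0,\dots,y_{r-1}$, we have
\[
A^f=A^h+A^g+w_0B^g,\qquad B^f=B^h,
\]
where $\delta$ is counted only once. We write $\bar w=(w_0,\dots,w_{m-1})$.

\subsection{Factors of Lie type}

\begin{lemma}\label{lem:factors}
If $f$ is of Lie type, so are $g$ and $h$. Moreover, the differential module $\U(\bar w)\otimes\fg(g)$, with connection $\ad(A^g+w_0B^g)$, has a horizontal basis.
\end{lemma}

\begin{proof}
Restriction to $k[\bar w]$ maps $\fg(f)$ onto $\fg(h)$. The module $\mathcal M=k[\bar w]\,\fg(f)$ has finite rank, and it is stable under brackets and under $\ad A^f$. By \eqref{eq:triangle} we have $B^f_j=B^h_j$ for $j<m$, and $B^f_m=B^h_m+B^g$. As $B^h_m$ is a $k[\bar w]$-combination of the earlier $B^h_j$, we get $B^g\in\mathcal M$.

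The elements of $\mathcal M$ which involve only the variables $y_0,\dots,y_{r-1}$ form a finite-dimensional Lie algebra over $k$. It is stable under $\ad A^g$, because $[\xi,A^f]=[\xi,A^g]+w_0[\xi,B^g]$ for such $\xi$. So it contains $\fg(g)$. Thus $\U(\bar w)\otimes\fg(g)$ is a subquotient of the trivial differential module $\U(\bar w)\otimes\fg(f)$, and is itself trivial.
\end{proof}

\begin{lemma}\label{lem:inner}
If $f=h\circ g$ is of Lie type and $g,h$ are indecomposable, then $g$ is linear.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:factors} and Proposition \ref{prop:lieint}, the results of Section \ref{sec:int} apply to each nonlinear factor. Suppose that $g$ is nonlinear, so that $\fg(g)$ is simple. Then $\ad B^g$ is nonzero, and it is nilpotent since $B^g=\partial_{r-1}$.

Assume first that $h$ is nonlinear, with boundary divisor $Z$ of local equation $s$. Then $w_0-c\,Ds/s$ is regular along $Z$ for some $c\in k^*$. If a horizontal vector has order $\mu$ along $Z$, its leading coefficient is killed by $\mu+c\ad B^g$. So $\mu=0$ and the leading coefficient lies in $\ker\ad B^g$. The determinant of a horizontal basis thus vanishes on $Z$. But its logarithmic derivative is regular along $Z$, as $\ad B^g$ has trace zero. This contradicts \eqref{eq:pole}.

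Assume now that $h$ is linear. Linear operators over $k$ factor into operators of order one, so $m=1$. Thus $w_0=\psi\lambda+\psi_0$, with $\psi\in\U^*$, $\psi_0\in\U$ and $D\lambda=0$. Put $F=\U(\lambda)^{\alg}$. By Proposition \ref{prop:tau}, sending a point to its isotropy algebra embeds $\Aff^r$ as an open subset of a variety of parabolic subalgebras of $\fg(g)$. This is a $D$-morphism for any forcing term. In a horizontal basis, the target is defined over the constants of $F$, and its constant points are dense. So $g(y)=w_0$ has infinitely many solutions in $F$.

Expand them as Puiseux series in $\lambda^{-1}$. The derivation does not increase the degree in $\lambda$. By Lemma \ref{lem:weight} and Proposition \ref{prop:euler}, $g$ is the sum of a term $cy^{r+1}$ with $c\neq0$ and of terms of degree at most $r$. So each solution has leading term $(\psi\lambda/c)^{1/(r+1)}$, for one of the $r+1$ choices of root. If two solutions $y$ and $y+\eta$ had the same leading term, with $\eta\neq0$, then $(r+1)cy^r\eta$ would dominate all other terms of $g(y+\eta)-g(y)$. Hence there are at most $r+1$ solutions, a contradiction.
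\end{proof}

\subsection{Splitting over an exceptional base}

\begin{lemma}\label{lem:split}
Let $h$ be indecomposable, nonlinear and of Lie type, normalized so that $w=\delta\tau/\tau$. Let $L\in k[\delta]$ have positive order. If $h\circ L$ is of Lie type, then $L(y)=\delta(ay)$ for some $a\in k^*$.
\end{lemma}

\begin{proof}
It is enough to show that every nonzero $\psi\in k$ with $L^*\psi=0$ is a constant. For such a $\psi$ we have $L=\psi^{-1}\delta\circ M$ with $M\in k[\delta]$. So $f_1=h\circ(\psi^{-1}\delta)$ is of Lie type, by Lemma \ref{lem:factors}. Its $D$-variety has coordinates $(\bar w,v)$, with $Dv=\psi w$. The field $\partial_v$ commutes with $A$ and $B$, so the elements of $\fg(f_1)$ have the form $\xi+F(\bar w)\partial_v$. We get an exact sequence
\[
0\to\mathfrak k\to\U\otimes\fg(f_1)\to\fa\to0,
\]
where $\fa=\U\otimes\fg(h)$ is simple and $\mathfrak k$ is a finite-dimensional $\fa$-module of functions.

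Let $\fp\subset\fa$ be the isotropy algebra of a point. Evaluation at that point generates the module $\mathfrak k^*$, since $\fa$ is transitive. It is killed by the parabolic subalgebra $\fp$, hence by $\fa$. So $\mathfrak k$ consists of scalars and is central. By Whitehead's lemma the sequence splits, through a map $\xi\mapsto\xi+F_\xi\partial_v$ onto the derived algebra, which is stable under $\ad D$.

The map $\xi\mapsto F_\xi$ is a cocycle. By Shapiro's lemma, the first cohomology of $\fa$ with values in the formal functions at our point is $H^1(\fp,\U)$, which is a line. It is generated by the cocycle $\xi\mapsto\xi\tau/\tau$, whose restriction to $\fp$ is the nonzero character of $\mathcal O(1)$. So
\[
F_\xi=\kappa\,\xi\tau/\tau+\xi\Phi
\]
for some $\kappa\in\U$ and some formal function $\Phi$. The partial derivatives of $\Phi$ are polynomials by \eqref{eq:triangle}, so $\Phi$ is a polynomial.

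If $\xi$ commutes with $D$, so does its lift, and then $DF_\xi=\psi\,\xi w$ and $D(\xi\tau/\tau)=\xi w$. Applying $D$ to the last display gives
\[
\xi\bigl((\psi-\kappa)w-D\Phi\bigr)=\delta(\kappa)\,\xi\tau/\tau .
\]
Such $\xi$ span $\fa$, and $\xi\tau/\tau$ is not a coboundary. Hence $\delta\kappa=0$ and $(\psi-\kappa)w-D\Phi\in\U$. Now $w$ has a simple pole along $Z$, and $D\Phi$ cannot have one. So $\psi=\kappa$ is a constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $f$ be of Lie type, and write $f=f_1\circ\dots\circ f_l$ with indecomposable factors. By Lemma \ref{lem:factors}, each $f_i$ and each $f_{i-1}\circ f_i$ is of Lie type. By Lemma \ref{lem:inner}, the factors $f_2,\dots,f_l$ are linear. If $f_1$ is linear, so is $f$. Otherwise $f_1$ is exceptional, by Proposition \ref{prop:lieint} and Theorem \ref{thm:indec}. If moreover $l>1$, we write $f=h\circ L$ as in Lemma \ref{lem:split}, absorbing the constant term of the linear factor into $h$. Then $h$ is standard and $f=h(\delta(ay))$.

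Conversely, linear and exceptional polynomials are of Lie type by Propositions \ref{prop:exc} and \ref{prop:open}. Let $h$ be standard of order $m$, with leading coefficient $1$. From the list, $\partial h/\partial w_{m-1}\in\iota w+k$, where $\iota$ is $m+1$, $m$ or $3$. Hence $\dv[A^h,\xi]=A^h(\dv\xi)+\iota\,\xi w$ for every vector field $\xi$. So the Lie homomorphism $\xi\mapsto\xi-\iota^{-1}(\dv\xi)\partial_v$ intertwines $\ad A^h$ and $\ad(A^h+w\partial_v)$, and it fixes $B$. It maps $\fg(h)$ onto $\fg(h\circ\delta)$, which is thus finite-dimensional.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Linear and exceptional equations are internal. Conversely, suppose that $p$ is almost internal. Then $k\langle y\rangle$ is algebraic over a differential subfield generated over $K$ by a tuple with internal type \cite[Lemma 3.6]{JinM}. By Lemma \ref{lem:luroth}, this subfield is $k\langle y\rangle$. So $p$ is internal, and $f$ is of Lie type.

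By the proof of Theorem \ref{thm:C}, either $f$ is linear, or it is indecomposable and exceptional, or $f=h(\delta(ay))$ with $h$ as in Lemma \ref{lem:split}. In the last case $v=ay$ is a primitive of $w$, transcendental over $\U(\bar w)$. By internality, $\U(\bar w,v)$ has a constant outside $\U(\bar w)$. This forces $w$ to be a derivative in $\U(\bar w)$, which is impossible as it has a simple pole along $Z$. The binding groups are given by Proposition \ref{prop:euler}.
\end{proof}

\section{Strong minimality and independence}\label{sec:min}

We use three results from the literature. In the first two, $p$ is a stationary nonalgebraic type of finite rank over a differential field $K$, and $a\models p$.

\begin{fact}[{\cite[Proposition 2.3]{MP}}, with the Zilber dichotomy]\label{fact:MP}
Suppose that $a$ is algebraic over $K\langle b\rangle$ for every tuple $b$ from $K\langle a\rangle$ that is not algebraic over $K$. Then either $p$ is almost $\C$-internal, or $a$ is interalgebraic over $K$ with a finite tuple of independent realizations of a locally modular minimal type over $K^{\alg}$.
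\end{fact}

\begin{fact}[{\cite[Theorem 3.6]{FJM}}]\label{fact:FJM}
If $p$ is orthogonal to $\C$ and any three distinct realizations of $p$ are independent, then any number of distinct realizations are independent.
\end{fact}

\begin{fact}[\cite{Chern}]\label{fact:web}
Three pairwise transverse foliations of rank $n$ on a connected manifold of dimension $2n$ determine a canonical affine connection. In particular, the vector fields preserving all three form a finite-dimensional Lie algebra.
\end{fact}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Theorem \ref{thm:B}, $p$ is not almost internal. By Lemma \ref{lem:luroth}, Fact \ref{fact:MP} applies, and the tuple it provides has length one by Lemma \ref{lem:exchange}. So $p$ is minimal and orthogonal to $\C$. As $Y$ is the set of realizations of $p$, it is strongly minimal.

Suppose that $a_1\neq a_2$ in $Y$ are dependent. Then $a_2$ is algebraic over $k(a_1,\dots,\delta^sa_1)$ for some least $s$. As an algebraic function of $a_1$ and its derivatives, $f(a_2)$ has order $n+s$. Since $f(a_2)=f(a_1)$, we get $s=0$. Comparing the coefficients of $\delta^na_1$ gives $\partial a_2/\partial a_1=1$, so $a_2=a_1+c$ with $c\in k^*$. Then $f(y+\lambda c)=f(y)$ for all integers $\lambda$, hence for all constants $\lambda$. So $Y$ contains $a_1+\C c$, which contradicts orthogonality.

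Suppose now that three distinct solutions $a_1,a_2,a_3$ are dependent. They are pairwise independent, so the coordinates $\delta^ia_3$, for $i<n$, are algebraic functions over $k$ of the coordinates of $(a_1,a_2)$ and of the $u_j=\delta^ju$. If they involved some $u_j$ with $j\geq0$ maximal, their derivatives would involve $u_{j+1}$, which equation \eqref{eq:main} forbids. So the Zariski locus $T\subset(\Aff^n)^3$ of the triple over $k$ has dimension $2n$, and $u$ is transcendental over $k(T)$.

Let $A$ and $B$ act diagonally on $(\Aff^n)^3$. If a polynomial $F$ over $k$ vanishes on $T$, then $AF+uBF$ vanishes at the triple, so $AF$ and $BF$ vanish on $T$. Thus $\fg(f)$ acts faithfully on $T$, preserving the foliations given by the three projections. These are generically pairwise transverse, because $T$ dominates each product of two factors. By Fact \ref{fact:web} and the Lefschetz principle, $f$ is of Lie type. Then $p$ is internal by Proposition \ref{prop:lieint}, a contradiction. Fact \ref{fact:FJM} now gives the independence of any number of solutions.

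Finally, let $n\geq2$. A linear $f$ is then decomposable. If $f=h\circ g$, the map $g$ partitions $Y$ into infinitely many infinite definable sets. If $f$ is exceptional, $Y$ is in definable bijection with the constant points of a variety of dimension $n$. In neither case is $Y$ strongly minimal.
\end{proof}

\begin{corollary}\label{cor:examples}
The following equations are strongly minimal, and their distinct solutions, together with their first derivatives, are algebraically independent over $k\langle u\rangle$:
\begin{enumerate}
\item $y''+cy'+Q(y)=u$, for any $c\in k$ and any $Q\in k[y]$ of degree at least two;
\item $y''+\mu(y^2-1)y'+y=u$, for any nonzero constant $\mu\in k$.
\end{enumerate}
\end{corollary}

\begin{proof}
Neither left side is exceptional, since $\pi$ does not have degree one. A decomposition would have the form $(\delta+a)(y'+q(y))+b$, because $f$ has degree at most one in $y'$. Writing $q^\delta$ for the polynomial obtained by differentiating the coefficients of $q$, we would have
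\[
\partial q/\partial y+a=\pi\qquad\text{and}\qquad q^\delta+aq+b=P(y,0).
\]
In (1), the first identity gives $\deg q\leq1$, and the second then gives $\deg Q\leq1$. In (2), the first gives $q=\frac\mu3y^3-(\mu+a)y+q_0$. The cubic terms of the second give $a=0$, and its linear terms then give $0=1$. So both are indecomposable, and Theorem \ref{thm:A} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} E. Akyildiz and J. B. Carrell, \emph{A generalization of the Kostant--Macdonald identity}, Proc. Natl. Acad. Sci. USA 86 (1989).

\bibitem{Buium} A. Buium, \emph{Differential function fields and moduli of algebraic varieties}, Lecture Notes in Math. 1226, Springer, 1986.

\bibitem{CGL} J. F. Cari\~nena, J. Grabowski and J. de Lucas, \emph{Superposition rules for higher-order systems and their applications}, J. Phys. A 45 (2012); arXiv:1111.4070.

\bibitem{Chern} S.-S. Chern, \emph{Eine Invariantentheorie der Dreigewebe aus $r$-dimensionalen Mannigfaltigkeiten im $R_{2r}$}, Abh. Math. Sem. Univ. Hamburg 11 (1936).

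\bibitem{DF} M. DeVilbiss and J. Freitag, \emph{Generic differential equations are strongly minimal}, Compos. Math. 159 (2023); arXiv:2106.02627.

\bibitem{DS} V. G. Drinfeld and V. V. Sokolov, \emph{Lie algebras and equations of Korteweg--de Vries type}, J. Soviet Math. 30 (1985).

\bibitem{EJ} C. Eagles and L. Jimenez, \emph{Splitting differential equations using Galois theory}, arXiv preprint, 2024.

\bibitem{EH} D. Eisenbud and J. Harris, \emph{Divisors on general curves and cuspidal rational curves}, Invent. Math. 74 (1983).

\bibitem{FJMN} J. Freitag, R. Jaoui, D. Marker and J. Nagloo, \emph{On the equations of Poizat and Li\'enard}, Int. Math. Res. Not. (2023).

\bibitem{FJM} J. Freitag, R. Jaoui and R. Moosa, \emph{When any three solutions are independent}, Invent. Math. 230 (2022); arXiv:2110.08123.

\bibitem{GL} J. Grabowski and J. de Lucas, \emph{Mixed superposition rules and the Riccati hierarchy}, J. Differential Equations 254 (2013); arXiv:1203.0123.

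\bibitem{GrL} A. M. Grundland and J. de Lucas, \emph{A Lie systems approach to the Riccati hierarchy and partial differential equations}, J. Differential Equations 263 (2017); arXiv:1612.00256.

\bibitem{Igonin} S. A. Igonin, \emph{Miura type transformations and homogeneous spaces}, J. Phys. A 38 (2005); arXiv:nlin/0412036.

\bibitem{Jaoui} R. Jaoui, \emph{Generic planar algebraic vector fields are strongly minimal and disintegrated}, Algebra Number Theory 15 (2021).

\bibitem{JM} R. Jaoui and R. Moosa, \emph{Abelian reduction in differential-algebraic and bimeromorphic geometry}, arXiv preprint, 2022.

\bibitem{JinM} R. Jin and R. Moosa, \emph{Internality of logarithmic-differential pullbacks}, Trans. Amer. Math. Soc. 373 (2020).

\bibitem{Kolchin} E. R. Kolchin, \emph{Extensions of differential fields, III}, Bull. Amer. Math. Soc. 53 (1947).

\bibitem{LS} S. Lie and G. Scheffers, \emph{Vorlesungen \"uber continuierliche Gruppen mit geometrischen und anderen Anwendungen}, Teubner, 1893.

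\bibitem{MP} R. Moosa and A. Pillay, \emph{Some model theory of fibrations and algebraic reductions}, Selecta Math. 20 (2014).

\bibitem{NP} J. Nagloo and A. Pillay, \emph{On algebraic relations between solutions of a generic Painlev\'e equation}, J. Reine Angew. Math. 726 (2017).

\bibitem{Pillay} A. Pillay, \emph{Geometric stability theory}, Oxford University Press, 1996.

\bibitem{Ritt} J. F. Ritt, \emph{Differential algebra}, Amer. Math. Soc., 1950.

\bibitem{V93} E. Vessiot, \emph{Sur une classe d'\'equations diff\'erentielles}, Ann. Sci. \'Ecole Norm. Sup. 10 (1893).

\bibitem{V95} E. Vessiot, \emph{Sur quelques \'equations diff\'erentielles ordinaires du second ordre}, Ann. Fac. Sci. Toulouse 9 (1895).

\bibitem{Wal} G. Wallenberg, \emph{Sur l'\'equation diff\'erentielle de Riccati du second ordre}, C. R. Acad. Sci. Paris 137 (1903).

\end{thebibliography}

\end{document}
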